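# Near-Optimal Fault-Tolerant Distance Preservers for a Single Pair and for Subsets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an undirected, unweighted graph on $n$ vertices and a set $S$ of $\sigma$ terminals, an $f$-fault-tolerant subset preserver is a subgraph that retains all distances between terminals after the failure of any $f$ edges. Bodwin, Grandoni, Parter, and Vassilevska Williams [ICALP 2017] asked how many edges are needed in the worst case, already for a single pair. For even $f$, they proved a lower bound of $\Omega(n^{2-4/(f+2)})$. The best upper bound, due to Bodwin and Parter [PODC 2021, JACM 2023], is $O(\sigma^{1/2^{f-1}}n^{2-1/2^{f-1}})$.

We improve both bounds and answer the question, up to polylogarithmic factors, for every even $f\ge4$ and every $\sigma\ge 2$. The worst-case size is $\widetilde\Theta(\sigma^{2/f}n^{2-2/f})$. For example, one pair and four failures require $\widetilde\Theta(n^{3/2})$ edges, where the known exponents were $4/3$ and $15/8$. The upper bound holds for every inclusion-minimal preserver, and the lower bound holds for every data structure. For odd $f\ge5$, we place the single-pair exponent between $2-2/(f-1)$ and $2-2/(f+1)$.

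## 1 Introduction

A network that has to survive failures must keep spare edges, and it is natural to ask how many are needed if no distance of interest may grow. We study this question for undirected, unweighted graphs $G$ with $n$ vertices and a constant number $f$ of failing edges. A subgraph $H\subseteq G$ is an *$f$-fault-tolerant ($f$-FT) preserver* for a set of vertex pairs if $d_{H-F}(s,t)=d_{G-F}(s,t)$ holds for each of the pairs $(s,t)$ and each set $F$ of at most $f$ edges. Its *size* is its number of edges.

**Sourcewise Preservers.** Let $S$ be a set of $\sigma$ terminals. For the pairs $S\times V$ and one failure, Parter and Peleg [17] proved that the worst-case size is $\Theta(\sigma^{1/2}n^{3/2})$. Parter [16] gave a lower bound of $\Omega(\sigma^{1/(f+1)}n^{2-1/(f+1)})$, which is tight for $f=2$ [14, 16]. For general $f$, Bodwin, Grandoni, Parter, and Vassilevska Williams [7] obtained the upper bound $\widetilde O(\sigma^{1/2^f}n^{2-1/2^f})$.¹

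**Single-Pair and Subset Preservers.** The first question posed in [7] is the worst-case size of a preserver for a *single pair*. The authors answered it for weighted undirected graphs, where the size jumps from $\Theta(n)$ for one failure to $\Theta(n^2)$ for two. For unweighted graphs, they showed that it is linear for $f=1$, superlinear for $f\ge2$, and $\Omega(n^{2-4/(f+2)})$ for even $f$.

*Subset preservers*, those for the pairs $S\times S$, have size $O(\sigma n)$ under one failure [6, 7]. Bodwin and Parter [8] showed that a suitable sourcewise preserver for $f-1$ failures is a subset preserver for $f$ failures. This gives the bound $O(\sigma^{1/2^{f-1}}n^{2-1/2^{f-1}})$. Their tiebreaking scheme was derandomized by Choudhary and Dhiman [12]. We are not aware of any $f\ge2$ for which the single-pair exponent was known.

¹ The $\widetilde O$-notation hides a factor $(\log n)^{c}$. The exponent $c$ and all hidden constants may depend on $f$. Logarithms are binary.

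### 1.1 Our Contribution

Our main result is the following upper bound, which we prove in Sections 3 and 4.

**Theorem 1.** *Let $k\ge2$ be a constant. For every undirected, unweighted $n$-vertex graph and every set of $\sigma$ terminals, every inclusion-minimal $2k$-FT subset preserver has $\widetilde O(\sigma^{1/k}n^{2-1/k})$ edges.*

Such a preserver can be computed in time $n^{O(k)}$ by deleting unnecessary edges one at a time. In Section 5, we give a matching lower bound.

**Theorem 2.** *Let $k\ge2$ be a constant and $2\le\sigma\le n$. There is an undirected, unweighted $n$-vertex graph with $\sigma$ terminals for which every $2k$-FT subset preserver has $\Omega(\sigma^{1/k}n^{2-1/k})$ edges. Any data structure that reports the distances between terminals under $2k$ edge failures takes this many bits on at least one $n$-vertex graph.*

**Corollary 3.** *For every even $f\ge4$, the worst-case size of an $f$-FT subset preserver is $\widetilde\Theta(\sigma^{2/f}n^{2-2/f})$. For a single pair, it is $\widetilde\Theta(n^{2-2/f})$.*

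The same expressions give the optimal space of a distance sensitivity oracle for these pairs if the query time is unrestricted. This was also asked in [7].

### 1.2 Comparison with Previous Work

Table 1 lists the exponents for a single pair. The bounds for odd $f$ follow by monotonicity and are not tight.

| Failures | Previous lower bound [7] | Theorem 2 | Theorem 1 | Previous upper bound [8] |
|---|---|---|---|---|
| $4$ | $4/3$ | $3/2$ | $3/2$ | $15/8$ |
| $5$ | | $3/2$ | $5/3$ | $31/16$ |
| $6$ | $3/2$ | $5/3$ | $5/3$ | $63/32$ |
| even $f\ge4$ | $2-4/(f+2)$ | $2-2/f$ | $2-2/f$ | $2-1/2^{f-1}$ |

*Table 1: Exponents of $n$ in the worst-case size of a single-pair preserver.*

Theorem 1 also lowers the exponent for three failures from $7/4$ to $3/2$. Better sourcewise preservers alone could not yield our bound. By the lower bound in [16], the reduction of [8] cannot go below $\sigma^{1/f}n^{2-1/f}$ edges. Preservers without failures have seen recent progress as well [11], but we do not use it.

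### 1.3 Techniques

**Counting by lengths.** Under one failure, the relevant detours to a target have different lengths. There are thus few short ones, and the long ones can be handled by disjointness or by pivots. This argument is due to Parter and Peleg [17], and versions of it underlie the oracles of Gupta and Singh [15] and of Bilò, Cohen, Friedrich, and Schirneck [5]. We extend its first half to any constant number of failures: only $\widetilde O(r+1)$ edges into a vertex are needed by replacement paths that exceed the original distance by at most $r$. The proof uses random sampling in the style of Clarkson and Shor [13].

**Spending failures on both sides.** If an edge is not accounted for by this count, its replacement path has $k-1$ far-away shortcuts on each side. A parity argument, extending the one of Afek et al. [2], charges each shortcut to a failure of its own. At most two failures then matter near the edge.

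**Forced arcs.** For the remaining edges, we prove an undirected distance analog of the $O(n+\sqrt{np\sigma})$ bound of Abboud and Bodwin [1] for sourcewise reachability preservers. Bodwin and Vassilevska Williams [9] gave a related bound for sources that are close to each other. Ours needs no such assumption.

**Open problems.** The exponent remains unknown for $f=2$ and for odd $f\ge3$. Our upper bound relies on undirected edges, and we do not know whether it extends to directed graphs or vertex failures. Can the preservers be built in time $\widetilde O(mn)$, where $m$ is the number of edges?

## 2 Preliminaries

We write $d_H$ for the distance in a graph $H$ and omit the subscript for the base graph $G$. A *geodesic* is a shortest path in $G$. The length of a path $P$ is $|P|$, and $P[u,v]$ is its subpath from $u$ to $v$. The *excess* of a $u$-$v$-path $P$ is $\operatorname{ex}(P)=|P|-d(u,v)$. Passing to a subpath does not increase the excess. Distances involving edges are measured from the closest endpoints. An *arc* $x\to y$ is an oriented edge.

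We use the standard fact that polynomially many subsets of an $m$-element set, each of size at least $\ell$, have a hitting set of size $O((m/\ell)\log n)$. We also need three published results.

**Lemma 4 (Afek et al. [2]).** *In an undirected, unweighted graph $H$, every shortest path of $H-F$ is a concatenation of at most $|F|+1$ shortest paths of $H$.*

**Lemma 5 (Baswana, Choudhary, and Roditty [4]).** *Every digraph with a root $h$ has a subgraph of maximum in-degree at most $2^f$ that preserves reachability from $h$ under any $f$ arc failures.*

We apply it as follows. Suppose that $z_1,\dots,z_j$ are vertices, and that each $z_i$ can be made the only one of them reachable from $h$ by deleting at most $f$ arcs. Adding a sink with an arc from each $z_i$ shows $j\le2^f$.

**Lemma 6 (Bartal [3]).** *For every $R\ge1$, there is a random partition of the vertices into clusters such that vertices in the same cluster have distance at most $R$, and each edge joins different clusters with probability $O((\log n)/R)$.*

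## 3 Two Counting Lemmas

All graphs in this section are undirected and unweighted and have at most $2n$ vertices.

### 3.1 Paths of Small Excess

A *selection system* in a graph $H$ with root $h$ consists of vertices $x_1,\dots,x_m$, integer costs $c_1,\dots,c_m$, and sets $F_1,\dots,F_m$ of at most $f$ edges. We require that each $\ell_i=d_{H-F_i}(h,x_i)+c_i$ is finite and that

$$\ell_i<d_{H-F_i}(h,x_j)+c_j\qquad\text{for all } j\ne i. \tag{1}$$

In particular, the $x_i$ are distinct. The *spread* of the system is $\max_i\ell_i-\min_j\,(d_H(h,x_j)+c_j)$.

**Lemma 7.** *A selection system with spread at most $r$ has $m=\widetilde O(r+1)$ members.*

*Proof.* Let $P_i$ be a shortest $h$-$x_i$-path in $H-F_i$, and let $\beta=C\log^3n$ for a large constant $C$. We show by induction on $q$ that $m\le(r+1)\beta^q$ if each $P_i$ is a concatenation of at most $q$ shortest paths of $H$. By Lemma 4, this suffices. For $q=0$, all $x_i$ equal $h$, so $m\le1$.

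Let $q\ge1$. Let $z_i$ be the end of the first piece of $P_i$, and set $R_i=P_i[z_i,x_i]$. Let $N_i$ be the number of indices $j$ for which $F_j$ contains an edge of $R_i$. Choose a power of two $N$ such that $I=\{i: N\le N_i+1<2N\}$ has $\Omega(m/\log n)$ elements.

Sample $J\subseteq I$ by including each index independently with probability $1/(8N)$, and let $B_i=\bigcup_{j\in J\setminus\{i\}}F_j$. We call $i\in I$ *clear* if $R_i$ avoids $B_i$. This has probability at least $3/4$. The *gain* of a clear index is

$$\gamma_i=|R_i|+c_i-\min_j\,\big(d_{H-B_i}(z_i,x_j)+c_j\big)\in[0,r].$$

Being clear and the gain are both independent of whether $i\in J$.

*Few sampled indices have a large gain.* We claim that, for each integer $w\ge0$, at most $2^f(r/\max\{w,1\}+1)$ indices in $J$ are clear with gain at least $w$.

Suppose $w\ge1$. The values $\ell_i-\gamma_i$ lie in a range of $r+1$ integers, which we split into blocks of $w$ consecutive integers. For distinct $i,l$ in one block, we have $\ell_l-\gamma_l<\ell_i$ and $F_i\subseteq B_l$. If some shortest $h$-$z_l$-path of $H$ avoided $F_i$, we could continue it along the path that defines $\gamma_l$, contradicting (1). For $w=0$, we group the indices by $\ell_i$ and continue along $R_l$ instead, again contradicting (1).

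So $F_i$ separates $h$ from $z_l$ in the shortest-path DAG of $H$ rooted in $h$, while $z_i$ stays reachable. By Lemma 5, each group has at most $2^f$ indices. This proves the claim.

*Few indices have a small gain.* If $N=1$, set $w=0$. Otherwise, each $R_i$ with $i\in I$ meets at least $N/2$ of the sets $F_j$. Taking the endpoints of the edges in a hitting family of these sets gives a set $U$ of $O((m/N)\log n)$ vertices that meets all such $R_i$. Set $w=\lfloor |I|/(4|U|\beta^{q-1})\rfloor$. In both cases,

$$N=O\big((w+1)\beta^{q-1}\log^2n\big). \tag{2}$$

Suppose $w\ge1$. Fix $J$ and $u\in U$, and let $B=\bigcup_{j\in J}F_j$. Consider the clear indices $i\in I\setminus J$ with $u\in R_i$ and $\gamma_i<w$. Their paths $P_i[u,x_i]$ avoid $B$ and have at most $q-1$ pieces. Since $u$ lies on $P_i$, inequality (1) shows that they form a selection system in $H-B$ with root $u$. Its spread is at most $w-1$, because $P_i[z_i,u]$ avoids $B$. By induction, it has at most $w\beta^{q-1}$ members. Summing over $u$, at most $|I|/4$ indices outside $J$ are clear with gain below $w$. This is trivially true for $w=0$ as well.

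*Combining the two.* By independence, the expected number of all clear indices with gain below $w$ is at most $\frac87\cdot\frac{|I|}4$. So, in expectation, at least $|I|/3$ indices are clear with gain at least $w$, and at least $|I|/(24N)$ of them lie in $J$. In particular, $w\le r$. The claim now gives $|I|=O(N(r+1)/(w+1))$. With (2), we get $m=O((r+1)\beta^{q-1}\log^3n)$. ∎

An arc $x\to y$ is *$(h,r)$-critical* in $H$ if there is a set $F$ of at most $f$ edges such that $d_{H-F}(h,y)\le d_H(h,y)+r<\infty$ and all shortest $h$-$y$-paths of $H-F$ end with $x\to y$.

**Corollary 8.** *For fixed $h$ and $y$, there are $\widetilde O(r+1)$ arcs into $y$ that are $(h,r)$-critical.*

*Proof.* The failure set of each such arc contains at most $f$ of the others. Hence, we can keep a $1/(2f+1)$ fraction of the arcs so that none lies in the failure set of another. Their initial vertices, with cost $0$, form a selection system of spread at most $r$ in $H-y$. ∎

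### 3.2 Chains of Forced Arcs

Let $B$ be a graph on $N$ vertices. A *potential* $u$ consists of a set of *active* vertices and an integer function $\varphi_u$ on the components that contain an active vertex. We require two properties:

- $\varphi_u$ changes by exactly $1$ along each edge of these components;
- every neighbor of an active vertex that has a larger value is also active.

An arc $x\to y$ is *forced* by $u$ if $y$ is active and $x$ is its only neighbor with a smaller value. A *chain* is a set of arcs that are forced by the same potential $u$ and lie on one path along which $\varphi_u$ increases.

**Lemma 9.** *If each vertex is active for at most $Z\le\operatorname{poly}(N)$ potentials, then any $p$ chains together contain $\widetilde O(N^{3/2}+\sqrt{NpZ})$ arcs.*

*Proof.* Make the chains disjoint, and call the potential of a chain the *owner* of its arcs. Different arcs into the same vertex have different owners. For an active vertex $y$, let its *shadow* $\operatorname{Sh}_u(y)$ be the set of vertices reachable from $y$ by $\varphi_u$-increasing paths, including $y$. Equivalently, $v\in\operatorname{Sh}_u(y)$ iff $\varphi_u(v)-\varphi_u(y)=d_B(y,v)$. The shadow of an arc is the shadow of its head under its owner.

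The shadow of an arc into $y$ contains $y$ and all neighbors of $y$ but one. Discarding at most $N^{3/2}$ arcs, we may thus assume that all shadows have at least $\sqrt N$ vertices. Losing a logarithmic factor, we may further assume that their sizes lie in $[\tau,2\tau)$ for some $\tau\ge\sqrt N$. Let $m$ be the number of remaining arcs.

Let $n_v(y)$ be the number of arcs into $y$ whose shadow contains $v$, and define

$$U_v(y)=\{u: y\text{ is active for }u,\ v\in\operatorname{Sh}_u(y),\ |\operatorname{Sh}_u(y)|<2\tau\}.$$

Then $\sum_{y,v}n_v(y)\ge\tau m$ and $\sum_{y,v}|U_v(y)|\le2\tau NZ$.

Let $x$ and $y$ be adjacent with $d_B(x,v)=d_B(y,v)+1$, and let $u\in U_v(x)$. Every shortest $x$-$v$-path is $\varphi_u$-increasing. Hence $\varphi_u(x)<\varphi_u(y)$ and $u\in U_v(y)$. In particular, $U_v(x)\subseteq U_v(y)$.

Now let $x\to y$ be one of the arcs counted by $n_v(y)$. It lies on a shortest $x$-$v$-path. The owners of the other $n_v(y)-1$ arcs belong to $U_v(y)$. They do not belong to $U_v(x)$, since $x$ is not their lower neighbor of $y$. Therefore,

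$$|U_v(y)|-|U_v(x)|\ge n_v(y)-1.$$

Fix a chain and a vertex $v$. The arcs of the chain with $v$ in their shadow lie on one shortest path to $v$, along which the sets $U_v$ grow. So the terms $(n_v(y)-1)/|U_v(y)|$ of these arcs sum to at most $1+\frac12+\dots+\frac1Z\le1+\ln Z$. The shadows along a chain are nested, so fewer than $2\tau$ vertices $v$ contribute for each chain. Summing over the pairs $(y,v)$ with $n_v(y)\ge1$ gives

$$\sum\frac{n_v(y)(n_v(y)-1)}{|U_v(y)|}\le2\tau p\,(1+\ln Z).$$

By the Cauchy–Schwarz inequality,

$$\tau m-N^2\le\sum(n_v(y)-1)\le2\tau\sqrt{NpZ(1+\ln Z)}.$$

Dividing by $\tau\ge\sqrt N$ proves the lemma. ∎

## 4 The Size of Minimal Preservers

In this section, we prove Theorem 1. Set

$$f=2k,\qquad D=(n/\sigma)^{1/k},\qquad\Delta=n/D=\sigma^{1/k}n^{1-1/k}.$$

Note that $\Delta\ge\max\{\sigma,\sqrt n\}$. We replace $G$ by the minimal preserver and show that it has $\widetilde O(n\Delta)$ edges.

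**Witnesses.** By minimality, every edge $e$ has a *witness* $(s,t,F,P)$. Here $s,t\in S$, $|F|\le f$, all shortest $s$-$t$-paths of $G-F$ use $e$, and $P$ is one of these paths. We write $e=(x,y)$ in the direction of $P$. Replacing a subpath of $P$ shows the following.

> **(W)** If $P[u,v]$ contains $e$, then every $u$-$v$-walk in $G-F$ of length at most $|P[u,v]|$ is a shortest path of $G-F$ and traverses $e$ from $x$ to $y$.

An edge $(x',y')$ of $P[x,t]$ is a *fork* if, in $G-F$, the vertex $x'$ has at least two neighbors that are closer to $t$. The next lemma is proved in Appendix A.

**Lemma 10.** *The subpath $P[x,t]$ can be chosen so that, for each of its vertices $z$, at most $1+\log n$ forks lie on all shortest $x$-$z$-paths of $G-F$.*

We choose both halves of $P$ in this way, so that we are free to reverse a witness. For each $\ell$, let $\operatorname{Piv}(\ell)$ be a set of $O((n/\ell)\log n)$ *pivots* that meets every $\ell$-vertex subpath of every witness path.

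**Scales.** The *parity vector* of a walk is the vector in $\mathbb F_2^F$ that records, modulo $2$, how often the walk uses each edge of $F$. Let $\operatorname{rk}_e(\Lambda)$ be the dimension of the span of the parity vectors of all closed walks in $G$ that have length at most $\Lambda$ and visit an endpoint of $e$.

The *scales* are the powers of two in $[64D,128n/\sigma]$. Let $\Lambda_0$ be the smallest one. For a scale $\Lambda$, define

$$M=\min\big\{n,\ (\sigma\Lambda n^{k-2})^{1/(k-1)}\big\},\qquad g=\frac n\Lambda+\sigma.$$

The formula for $M$ evaluates to $\Delta$ at $\Lambda=D$. As $k\ge2$, the ratio $M/\Lambda$ is non-increasing in $\Lambda$, and $\sigma n\le\Delta^2$. We obtain

$$M=O(\Delta)\text{ at }\Lambda_0,\qquad\text{and}\qquad g\le2\Delta,\quad gM\le2\Delta^2\text{ at every scale.} \tag{3}$$

At the largest scale, we have $M=n$. We distinguish two cases for an edge $e$.

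- **Crowded case.** We have $\operatorname{rk}_e(\Lambda_0)\ge3$. We assign the scale $\Lambda_0$ to $e$.
- **Dual-failure case.** Otherwise, we assign to $e$ the largest scale $\Lambda$ with $\operatorname{rk}_e(\Lambda)\le2$.

In both cases, an edge of scale $\Lambda$ satisfies $\operatorname{rk}_e(2\Lambda)\ge3$ unless $M=n$.

### 4.1 Anchors and the Crowded Case

**Lemma 11.** *Let $\Lambda$ be a scale with $M\le n/2$. There is a set $\mathcal A$ of pairs $(h,r)$, called anchors, with $r\ge\Lambda$ and $\sum_{(h,r)\in\mathcal A}r=\widetilde O(M)$, that has the following property. For every edge of scale $\Lambda$, after possibly reversing its witness, some anchor $(h,r)$ has $h$ on $P[s,x]$ and $\operatorname{ex}(P[h,x])\le r$.*

*Proof.* Let $L=\lfloor n/M\rfloor\ge2$ and $\lambda_j=\Lambda L^j$. The anchors are

- $(h,8\lambda_{k-2})$ for $h\in S$, and
- $(h,8\lambda_j)$ for $0\le j\le k-3$ and $h\in\operatorname{Piv}(\lambda_{j+1}/2)$.

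The first kind contributes $8\sigma\lambda_{k-2}\le8\sigma\Lambda(n/M)^{k-2}=8M$ to the sum. The second kind contributes $\widetilde O(n/L)=\widetilde O(M)$.

Fix an edge of scale $\Lambda$. For $0\le j\le k-2$, let $v_j$ be the vertex $\lambda_j$ steps before $x$ on $P$, or $s$ if there is no such vertex. Let $v_{k-1}=s$. This defines $k-1$ segments $P[v_{j+1},v_j]$. Define $k-1$ segments between $y$ and $t$ symmetrically. All $2k-2$ segments are edge-disjoint.

We claim that one of them has excess at most $6\Lambda$. Suppose not, and choose a geodesic between the ends of each segment. Also choose three closed walks of length at most $2\Lambda$ with independent parity vectors. These $2k+1$ walks have parity vectors in a space of dimension at most $2k$. So some of the vectors sum to zero, and at least one of those belongs to a geodesic.

Add to $P$, modulo $2$, the walks in this dependency and the segments that correspond to its geodesics. The resulting edge set avoids $F$, and its vertices of odd degree are exactly $s$ and $t$. It has fewer than $|P|$ edges, because each geodesic saves more than $6\Lambda$ edges and the closed walks add at most $6\Lambda$ in total. It contains an $s$-$t$-path in $G-F$ shorter than $P$, a contradiction.

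After possibly reversing the witness, some $P[v_{j+1},v_j]$ has excess at most $6\Lambda$. Every vertex $h$ on it satisfies $\operatorname{ex}(P[h,x])\le6\Lambda+2\lambda_j\le8\lambda_j$. If $v_{j+1}=s$, we use the anchor $(s,8\lambda_{k-2})$. Otherwise, $j\le k-3$ and the segment has at least $\lambda_{j+1}/2$ vertices, so it contains a suitable pivot. ∎

From now on, witnesses are oriented as in Lemma 11 whenever it applies. The crowded case is now immediate. If $M>n/2$ at $\Lambda_0$, then $n^2=O(n\Delta)$ by (3). Otherwise, every crowded edge is $(h,r+2)$-critical for its anchor $(h,r)$. Corollary 8 bounds their number by $\widetilde O(nM)=\widetilde O(n\Delta)$.

### 4.2 Reducing to One Local Failure

Let $e$ be an edge of scale $\Lambda$ in the dual-failure case. The span that defines $\operatorname{rk}_e(\Lambda)$ has dimension at most $2$. Choose a minimal set $F'\subseteq F$ of coordinates such that the projection of the span onto $F'$ is injective. Then $|F'|\le2$, and each edge of $F'$ is within distance $\Lambda/2$ of $e$. Moreover, the following holds.

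> **(L)** If $u$ and $v$ are within distance $\Lambda/4$ of $x$ in $G-F$, then every $u$-$v$-path in $G-F'$ of length at most $\Lambda/2$ avoids $F$.

Indeed, we can close the path to a walk through $x$ of length at most $\Lambda$ using edges of $G-F$. Its parity vector vanishes on $F'$ and hence everywhere. The path uses no edge twice, so it contains no edge of $F$.

Let $e^*$ be an edge of $F'$ closest to $e$, and let $G^*=G-e^*$. The *radius* $\rho$ of $e$ is the largest power of two with $\rho\le d(e,e^*)+1$. If $F'=\emptyset$, we set $G^*=G$ and $\rho=\Lambda$. In all cases, $\rho\le\Lambda$.

There are $O(\log^2n)$ combinations of scale and radius. We fix one of them and let $E'$ be the set of its edges. It remains to prove $|E'|=\widetilde O(n\Delta)$.

Let $A=S\cup\operatorname{Piv}(\Lambda/8)$, so $|A|=\widetilde O(g)$. For each $e\in E'$, choose $a\in A$ on $P[s,x]$ and $b\in A$ on $P[y,t]$. We can do so such that both are at most $\Lambda/4$ steps from $x$, and either $b=t$ or $|P[x,b]|>\Lambda/8$.

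**Lemma 12.** *There is a position $v^*$, either a vertex of $P[a,b]$ other than $a$ or a position after $b$, such that the following holds for all vertices $v$ of $P[a,b]$.*

1. *If $v$ is before $v^*$, then $G^*$ and $G-F$ have the same shortest $a$-$v$-paths.*
2. *If $v$ is at or after $v^*$, then $G^*$ and $G-F$ have the same shortest $v$-$b$-paths.*

*Proof.* If $|F'|\le1$, then $G^*=G-F'$. By (L), we can place $v^*$ after $b$.

Otherwise, let $e^{**}$ be the second edge of $F'$. Let $v^*$ be the first vertex for which $G^*$ has an $a$-$v^*$-path $Q$ through $e^{**}$ with $|Q|\le|P[a,v^*]|$. If there is none, place $v^*$ after $b$. For $v$ before $v^*$, the shortest $a$-$v$-paths of $G^*$ avoid $F'$, so they avoid $F$ by (L). This proves the first statement.

Let $v$ be at or after $v^*$, and suppose a shortest $v$-$b$-path $Q'$ of $G^*$ uses $e^{**}$. The concatenation of $Q$, $P[v^*,v]$, and $Q'$ has length at most $|P[a,b]|$ and uses $e^{**}$ exactly twice. The edges it uses an odd number of times contain an $a$-$b$-path in $G-F'$ that is shorter than $P[a,b]$. By (L), this path avoids $F$, a contradiction. So every such $Q'$ avoids $F'$, and (L) gives the second statement. ∎

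This already gives a bound that is good for small radii.

**Lemma 13.** *We have $|E'|=\widetilde O(ng\rho)$.*

*Proof.* We use (W) and Lemma 12.

- If $y$ is before $v^*$, then $x\to y$ is $(a,0)$-critical in $G^*$.
- If $y=v^*$, then $d_{G^*}(a,y)\ge d_{G^*}(a,x)-1=|P[a,y]|-2$. So $x\to y$ is $(a,2)$-critical in $G^*$.
- Otherwise, $x$ is at or after $v^*$, and $y\to x$ is $(b,0)$-critical in $G^*$.

Fix the root $c\in A$, the head $v$ of the critical arc, and one $c$-$v$-geodesic. If $e^*$ does not exist or is not on that geodesic, the arc is $(c,2)$-critical in $G$. Otherwise, $e^*$ is one of the $O(\rho)$ edges of the geodesic within distance $2\rho$ of $v$. Applying Corollary 8 to $G$ and to these $O(\rho)$ graphs $G-e^*$ gives $\widetilde O(\rho)$ arcs for each pair $(c,v)$. ∎

By (3), we may now assume $\rho\ge C\log n$ for a large constant $C$.

### 4.3 Covering the Edges by Few Geodesics

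The *tail* of $e\in E'$ consists of the first $\rho/16$ edges of $P[x,t]$, or all of them if there are fewer. A path of length at most $\rho/16$ from $x$ cannot reach $F'$. So (L) and (W) imply the following.

> **(T)** For each vertex $v\ne x$ on the tail, the $x$-$v$-geodesics are exactly the shortest $x$-$v$-paths of $G-F$, and all of them start with $e$.

In particular, $e$ is determined by $x$ and any other vertex of its tail. We discard the at most $n\sigma\le n\Delta$ edges whose tail contains $t$. Every other edge gets a pivot $z\in\operatorname{Piv}(\rho/16)$ on its tail with $z\ne x$. When several edges $e_i$ are involved, we index their witnesses accordingly.

The next lemma says that the failures of one edge do not block the routes of another. Its proof is in Appendix A.

**Lemma 14.** *After discarding $O(n^{3/2})$ further edges from $E'$, the following holds. If $e_i$ and $e_l$ have the same pivot $z$, then every $x_i$-$z$-geodesic avoids $F_l$.*

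Consider the remaining edges with pivot $z$. By (T), their initial vertices are distinct. We say that $e_l$ *covers* $e_i$ if $e_i$ lies on every $x_l$-$z$-geodesic. This relation is reflexive by (T) and clearly transitive. It is antisymmetric because $d(x_i,z)<d(x_l,z)$ whenever $e_l$ covers $e_i\neq e_l$. A *leader* is an edge that is covered by no other. Every remaining edge is covered by some leader.

**Lemma 15.** *There are $\widetilde O(nM/\rho)$ leaders.*

*Proof.* We show that each of the $\widetilde O(n/\rho)$ pivots $z$ has $\widetilde O(M)$ leaders. This is trivial if $M>n/2$. Otherwise, fix an anchor $(h,r)$ and consider the leaders $e_i$ with pivot $z$ and this anchor. Let $H$ be $G$ without these leaders, and set $c_i=d(x_i,z)$. We claim that the $x_i$, $c_i$, and $F_i$ form a selection system in $H$ with root $h$.

Let $i\ne l$. Since $e_i$ does not cover $e_l$, some $x_i$-$z$-geodesic avoids $e_l$. By Lemma 14, it also avoids $F_l$. Applying (W) to $P_l[h,z]$ gives

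$$d_{G-F_l-e_l}(h,x_i)+c_i>|P_l[h,z]|. \tag{4}$$

In particular, $x_i$ is not on $P_l[h,x_l]$, so this path lies in $H$. It follows that $d_{H-F_l}(h,x_l)+c_l=|P_l[h,z]|$, and (4) implies (1).

For the spread, note that $d_H(h,x_i)+c_i\ge d(h,z)$ for all $i$, whereas

$$|P_l[h,z]|\le d(h,x_l)+r+c_l\le d(h,z)+r+2c_l\le d(h,z)+2r.$$

The last step uses $c_l\le\Lambda/16$ and $r\ge\Lambda$. Lemma 7 gives $\widetilde O(r)$ leaders for this anchor. Summing over the anchors completes the proof. ∎

### 4.4 From Geodesics to Chains

**Lemma 16.** *We have $|E'|=\widetilde O\big(n\Delta+nM/\rho+n\sqrt{gM}\big)$.*

*Proof.* Let $p=\widetilde O(nM/\rho)$ be the number of leaders. Assign each remaining edge to a leader that covers it.

*Orienting the edges.* Fix a leader $e=(x,y)$ with pivot $z$. All notation below refers to the witness of this leader. Each assigned edge $(x',y')$ lies on the geodesic $P[x,z]$, which is part of $P[a,b]$.

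Suppose $y'$ is before $v^*$. By Lemma 12 and (W), every shortest $a$-$y'$-path of $G^*$ is a shortest path of $G-F$ through $x$. Its part from $x$ to $y'$, followed by $P[y',z]$, is an $x$-$z$-geodesic by (T). This geodesic contains $(x',y')$. So $x'$ is the only neighbor of $y'$ in $G^*$ that is closer to $a$. We give the arc $x'\to y'$ the *source* $(a,e^*)$.

Suppose instead that $x'$ is at or after $v^*$ and that $(x',y')$ is not a fork. By Lemma 12, every shortest $x'$-$b$-path of $G^*$ extends along $P$ to a shortest $x'$-$t$-path of $G-F$. It must therefore start with $(x',y')$. So $y'$ is the only neighbor of $x'$ in $G^*$ that is closer to $b$. We give the arc $y'\to x'$ the source $(b,e^*)$.

This leaves the edge that enters $v^*$ and, by Lemma 10 and (T), at most $1+\log n$ forks. We discard those, which are $\widetilde O(p)$ edges over all leaders. The other arcs form at most $2p$ groups. The arcs of a group have a common source $(c,e^*)$ and lie on a part of a tail along which $d_{G^*}(c,\cdot)$ increases.

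*Localizing.* Apply Lemma 6 with $R=\rho/4$. Since $\rho\ge C\log n$, Markov's inequality gives a partition in which at least half of the arcs lie inside clusters and the tails of the leaders are cut into $O(p\log n)$ pieces. We keep only the arcs inside clusters and split the groups accordingly.

Call a cluster *eligible* for $e^*$ if it contains no endpoint of $e^*$ and all its vertices are within distance $4\rho$ of $e^*$. The vertices of a leader's tail have distance more than $\rho/4$ and at most $3\rho$ from its edge $e^*$. So every kept arc lies in a cluster that is eligible for the edge of its source.

*Defining the potentials.* Let $\widehat G$ be the bipartite double cover of $G$. It has the vertices $(v,0)$ and $(v,1)$ for each $v$, and two edges $\{(v,i),(v',1-i)\}$ for each edge $\{v,v'\}$. Let $B\subseteq\widehat G$ consist of the copies of the edges inside clusters.

For a source $u=(c,e^*)$, let $\psi_c$ be the distance from $(c,0)$ in $\widehat G$. Let $\varphi_u$ be that distance after deleting both copies of $e^*$. Declare $(v,i)$ active for $u$ if the cluster of $v$ is eligible for $e^*$ and

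$$\psi_c(v,i)<\varphi_u(v,i)<\infty.$$

If the source has no edge $e^*$, then $\varphi_u=\psi_c$ and no vertex is active.

This defines a potential on $B$. Indeed, $\widehat G$ is bipartite and eligible clusters avoid $e^*$, so $\varphi_u$ changes by exactly $1$ along the edges of the relevant components. A step that increases $\varphi_u$ increases $\psi_c$ by at most $1$, so it preserves activity.

If $(v,i)$ is active for $(c,e^*)$, then a copy of $e^*$ lies on every shortest path from $(c,0)$ to $(v,i)$. That copy is within distance $4\rho$ of $(v,0)$ or $(v,1)$. A fixed shortest path has only $O(\rho)$ such edges. Hence, each vertex is active for at most $Z=\widetilde O(g\rho)$ potentials.

*Counting.* Lift each kept arc with source $u=(c,e^*)$ to $B$ by mapping its endpoints $v$ to $(v,\,d_{G^*}(c,v)\bmod2)$. In $\widehat G$ without the copies of $e^*$, the head of the lifted arc has only one neighbor with a smaller value of $\varphi_u$, namely the initial vertex of the arc.

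If the head is not active, then $\varphi_u=\psi_c$ there, and the lifted arc is $((c,0),0)$-critical in $\widehat G$. By Corollary 8, there are $\widetilde O(ng)=\widetilde O(n\Delta)$ such arcs. All other lifted arcs are forced, and they form $\widetilde O(p)$ chains. By Lemma 9, their number is

$$\widetilde O\big(n^{3/2}+\sqrt{n\cdot(nM/\rho)\cdot g\rho}\big)=\widetilde O\big(n\Delta+n\sqrt{gM}\big).$$

Adding the discarded edges gives the claimed bound. ∎

*Proof of Theorem 1.* The crowded edges were counted in Section 4.1. For a class $E'$ in the dual-failure case, we use Lemma 13 if $\rho<C\log n$ or $\rho\le\sqrt{M/g}$, and Lemma 16 otherwise. Either way, $|E'|=\widetilde O(n\Delta+n\sqrt{gM})$. By (3), this is $\widetilde O(n\Delta)$. There are $O(\log^2n)$ classes. ∎

## 5 Size Lower Bound

We use the recursive trees of Parter [16]. In [7], two such trees are joined by a complete bipartite graph. We instead reserve two failures for a pattern of rails and rungs, which Chakraborty, Chatterjee, and Choudhary [10] used for dual-failure reachability.

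*Proof of Theorem 2.* Let $D\ge1$ be an integer to be chosen later.

*Trees.* We define rooted trees $T_j$, each with $D^j$ leaves whose depths are distinct consecutive integers. The tree $T_0$ is a single vertex, which is also its leaf. For $j\ge1$, take a path $v_1,\dots,v_D$ with root $v_1$. Join each $v_i$ to the root of its own copy of $T_{j-1}$ by a path with $(D-i)(D^{j-1}+1)+1$ edges.

The root of the $i$-th copy has depth $D^j+D-iD^{j-1}$. So the leaves have the required depths, and later copies are shallower. The tree has $O(D^{j+1})$ vertices.

For each leaf $\alpha$, there is a set $F_\alpha$ of at most $j$ edges whose removal makes $\alpha$ the shallowest leaf connected to the root. If $\alpha$ is in the $i$-th copy, we remove $\{v_i,v_{i+1}\}$, if it exists, and recurse in that copy.

*The graph.* Take $\sigma'$ *source trees* and $\sigma'$ *target trees*, all copies of $T_{k-1}$. Their roots are the terminals. Attach to each leaf $\alpha$ of a source tree a path $x_{\alpha,1},\dots,x_{\alpha,D}$ with $x_{\alpha,1}=\alpha$. Attach to each leaf $\beta$ of a target tree a path $y_{\beta,1},\dots,y_{\beta,D}$ with $y_{\beta,D}=\beta$. We call these paths *rails*. Finally, add the *rung* $\{x_{\alpha,j},y_{\beta,j}\}$ for all $\alpha$, $\beta$, and $j$.

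The graph has at most $c\,\sigma'D^k$ vertices for a constant $c$, and it has $\sigma'^2D^{2k-1}$ rungs. Choose $\sigma'=\min\{\lfloor\sigma/2\rfloor,\lfloor n/c\rfloor\}$ and $D=\lfloor(n/(c\sigma'))^{1/k}\rfloor$. Pad the graph with isolated vertices, and pad the terminal set arbitrarily. The number of rungs is then $\Omega(\sigma^{1/k}n^{2-1/k})$.

*Every rung is needed.* Fix $\alpha,\beta,j$, and let $s$ and $t$ be the roots above $\alpha$ and $\beta$. Let $F$ consist of $F_\alpha$, $F_\beta$, and the edges $\{x_{\alpha,j},x_{\alpha,j+1}\}$ and $\{y_{\beta,j-1},y_{\beta,j}\}$, as far as they exist. Then $|F|\le2k$. The path through the rung $\{x_{\alpha,j},y_{\beta,j}\}$ avoids $F$ and has length

$$\ell=\operatorname{depth}(\alpha)+D+\operatorname{depth}(\beta).$$

Consider any $s$-$t$-path that avoids $F$. Let $\alpha'$ be its first leaf and $\beta'$ its last. Then $\operatorname{depth}(\alpha')\ge\operatorname{depth}(\alpha)$, with equality only if $\alpha'=\alpha$. The same holds for $\beta'$ and $\beta$.

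Give position $1$ to all vertices of source trees, position $D$ to all vertices of target trees, and position $i$ to all $x_{\cdot,i}$ and $y_{\cdot,i}$. Only rail edges change the position, each by one. Only rungs connect the source side with the target side. So the part of the path from $\alpha'$ to $\beta'$ has at least $D$ edges. Equality requires that it follows the rail of $\alpha'$ forward, takes one rung, and follows the rail of $\beta'$ forward.

A path of length at most $\ell$ therefore uses a rung $\{x_{\alpha,i},y_{\beta,i}\}$ in this way. The two failed rail edges force $i\le j$ and $i\ge j$. So every preserver contains every rung.

The argument is unaffected if an arbitrary set of rungs is deleted: the query $(s,t,F)$ has the answer $\ell$ iff the rung $\{x_{\alpha,j},y_{\beta,j}\}$ is present. A data structure must thus distinguish all subsets of the rungs, which takes one bit per rung on at least one of these graphs. ∎

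## References

1. A. Abboud and G. Bodwin. Reachability preservers: New extremal bounds and approximation algorithms. SODA 2018.
2. Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen, and M. Merritt. Restoration by path concatenation: Fast recovery of MPLS paths. *Distributed Computing*, 2002.
3. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
4. S. Baswana, K. Choudhary, and L. Roditty. Fault-tolerant subgraph for single-source reachability: General and optimal. *SIAM Journal on Computing*, 2018.
5. D. Bilò, S. Cohen, T. Friedrich, and M. Schirneck. Near-optimal deterministic single-source distance sensitivity oracles. ESA 2021.
6. G. Bodwin, K. Choudhary, M. Parter, and N. Shahar. New fault tolerant subset preservers. ICALP 2020.
7. G. Bodwin, F. Grandoni, M. Parter, and V. Vassilevska Williams. Preserving distances in very faulty graphs. ICALP 2017. arXiv:1703.10293.
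8. G. Bodwin and M. Parter. Restorable shortest path tiebreaking for edge-faulty graphs. PODC 2021; *Journal of the ACM*, 2023. arXiv:2102.10174.
9. G. Bodwin and V. Vassilevska Williams. Better distance preservers and additive spanners. SODA 2016.
10. D. Chakraborty, K. Chatterjee, and K. Choudhary. Pairwise reachability oracles and preservers under failures. ICALP 2022.
11. Y. Chen, Y. Chen, Z. Tan, and M. Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.
12. K. Choudhary and R. Dhiman. A deterministic approach to shortest path restoration in edge faulty graphs. STACS 2025.
13. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete & Computational Geometry*, 1989.
14. M. Gupta and S. Khan. Multiple source dual fault tolerant BFS trees. ICALP 2017.
15. M. Gupta and A. Singh. Generic single edge fault tolerant exact distance oracle. ICALP 2018.
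16. M. Parter. Dual failure resilient BFS structure. PODC 2015.
17. M. Parter and D. Peleg. Sparse fault-tolerant BFS structures. *ACM Transactions on Algorithms*, 2016.

## A Omitted Proofs of Section 4

*Proof of Lemma 10.* Walk from $x$ to $t$ in $G-F$, always moving to a uniformly random neighbor that is closer to $t$. The result is a shortest $x$-$t$-path, and it starts with $e$ by (W).

For a vertex $z$ on some shortest $x$-$t$-path of $G-F$, let $b(z)$ be the number of arcs $x'\to y'$ such that the arc lies on all shortest $x$-$z$-paths of $G-F$ and $x'$ has at least two neighbors closer to $t$. To visit $z$, the walk has to take all of these arcs. It takes each with conditional probability at most $1/2$, so it visits $z$ with probability at most $2^{-b(z)}$. By a union bound, with probability at least $1/2$, it visits no vertex with $b(z)>1+\log n$. ∎

*Proof of Lemma 14.* Call a vertex *heavy* if its degree is at least $(f+2)\sqrt n$. We first discard the $O(n^{3/2})$ edges $(x,y)$ for which $x$ is not heavy.

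Let $W$ be a maximal set of heavy vertices any two of which have at most $f$ common neighbors. Then $|W|<\lceil\sqrt n\rceil$. Otherwise, $j=\lceil\sqrt n\rceil\le2\sqrt n$ of them would together have at least $j(f+2)\sqrt n-fj^2/2>n$ neighbors. By maximality, each heavy vertex $x$ belongs to $W$ or has $f+1$ common neighbors with a vertex of $W$. So there is a vertex $w(x)\in W$ that remains within distance $2$ of $x$ after any $f$ edge failures.

Call a pair $\{w,w'\}\subseteq W$ *fragile* if some set of at most $f$ edges has the property that, after its removal, $w$ and $w'$ have distance more than $\Lambda/8+4$. Fix one such set $F_{ww'}$ for each fragile pair. Discard the edge $(x,y)$ if its tail contains an edge of $F_{w(x)w'}$ for some $w'$. For a fixed $x$, these sets have $O(\sqrt n)$ endpoints in total. By (T), each endpoint other than $x$ lies on the tail of at most one edge that starts in $x$. We thus discard $O(n^{3/2})$ edges.

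Let $e_i$ and $e_l$ be remaining edges with the same pivot $z$, and let $w=w(x_i)$ and $w'=w(x_l)$. If $\{w,w'\}$ were fragile, both tails would avoid $F_{ww'}$. They would connect $w$ and $w'$ in $G-F_{ww'}$ by a walk of length at most $2+\rho/8+2\le\Lambda/8+4$, a contradiction. So the pair is not fragile, or $w=w'$. As $\Lambda\ge64$, we get

$$d_{G-F_l}(x_l,x_i)\le\Lambda/8+8\le\Lambda/4.$$

We also have $d_{G-F_l}(x_l,z)\le\rho/16\le\Lambda/4$.

Finally, an $x_i$-$z$-geodesic has length at most $\rho/16$, so it stays within distance $\rho/8<\rho-1$ of $x_l$. It therefore avoids $F'_l$. By (L), applied to the witness of $e_l$, it avoids $F_l$. ∎
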